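\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dist}{\operatorname{dist}}
\def\im{{\rm i}}
\numberwithin{equation}{section}

\begin{document}

\title{\bf Global space-time bounds for the focusing cubic NLS equation on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
There is a finite exponent $s$ such that an $H^1$ solution of the focusing cubic NLS equation on the line lies in $L^s(\R^2)$ exactly when it carries no solitons. The norm is then controlled by the $H^1$ norm of the datum. We prove a corresponding bound for $L^2$ data which depends on the mass alone, and extend it to data with solitons by B\"acklund transformations. No weights or genericity conditions are imposed.
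\end{abstract}

\section{Introduction}

This paper concerns global dispersive estimates for the initial value problem
\begin{equation}\label{eq:nls}
\im u_t+u_{xx}+2|u|^2u=0,\qquad u(0)=u_0\in L^2(\R).
\end{equation}
Solutions are always those of the following theorem of Tsutsumi \cite{Ts}.

\begin{theorem}\label{th:L2}
For every $u_0\in L^2(\R)$, the Duhamel form of \eqref{eq:nls} has a unique solution in $C(\R,L^2)\cap L^4_{loc}(\R,L^\infty)$. The $L^2$ norm is conserved, and $u(t)$ depends continuously on $u_0$ in $L^2$. If $\|u_0\|_{L^2}\le1$, the $L^4_tL^\infty_x$ norm of $u$ on any unit time interval is bounded by an absolute constant.
\end{theorem}

\begin{remark}\label{rem:zs}
The solitons carried by $u$ are read off the Zakharov--Shabat system
\begin{equation}\label{eq:zs}
\psi_x=-\im z\sigma_3\psi+Q(U)\psi,\qquad
Q(U)=\begin{pmatrix}0&U\\-\overline U&0\end{pmatrix},\quad
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
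\end{equation}
An \emph{eigenvalue} of the potential $U$ is a point $z$ of the open upper half-plane $\C_+$ at which \eqref{eq:zs} has a nonzero $L^2$ solution. The eigenvalues $z_1,z_2,\dots$ of $u(t)$ do not depend on $t$. We list them with multiplicity, and there may be infinitely many.

If $\psi\ne0$ is any solution of \eqref{eq:zs} at $z=\zeta\in\C_+$, the potential
\begin{equation}\label{eq:back}
\widetilde U=U+4\Im\zeta\,\frac{\psi_1\overline\psi_2}{|\psi|^2}
\end{equation}
is called a B\"acklund transform of $U$ at $\zeta$. Let $\mathcal S(u_0)$ be the set of multisoliton profiles obtained from $0$ by successive transforms at $z_k,\dots,z_1$, for some finite $k\ge0$.
\end{remark}

\noindent{\em Notations:} we write $I_n=[n,n+1]$ and $\|f\|_{ul}=\sup_{x_0}\|f\|_{L^2(x_0,x_0+1)}$. The letters $C,c$ denote positive absolute constants, which may change from line to line. The symmetry $u\mapsto\lambda u(\lambda^2t,\lambda x)$ multiplies both the mass and the eigenvalues by $\lambda$. Hence the condition $\|u_0\|_{L^2}\le1$ below is only a normalization.

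\begin{theorem}\label{th:main}
There are absolute constants $s<\infty$ and $C$ with the following properties.
\begin{itemize}
\item[(1)] If $\|u_0\|_{L^2}\le1$ and $u_0$ has no eigenvalues, then
\begin{equation}\label{eq:main1}
\sum_{n\in\Z}\Big(\sup_{t\in I_n}\|u(t)\|_{ul}^s+\|u\|_{L^4(I_n\times\R)}^s\Big)\le C .
\end{equation}
\item[(2)] Let $u_0\in H^1(\R)$. Then $u\in L^s(\R^2)$ if and only if $u_0$ has no eigenvalues. In that case $\|u\|_{L^s(\R^2)}$ is bounded in terms of $\|u_0\|_{H^1}$ only.
\item[(3)] For every $u_0$ with $\|u_0\|_{L^2}\le1$,
\begin{equation}\label{eq:main3}
\sum_{n\in\Z}\ \sup_{t\in I_n,\ x_0\in\R}\ \inf_{\varphi\in\mathcal S(u_0)}\|u(t)-\varphi\|^s_{L^2(x_0,x_0+1)}\le C .
\end{equation}
\end{itemize}
\end{theorem}

A single eigenvalue makes the sum in \eqref{eq:main1} infinite, see Lemma \ref{lem:nec} at the end of the paper. The hypotheses are invariant under time translation, so no pointwise decay rate can hold uniformly over these data.

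For the defocusing equation, global bounds of this kind come from interaction Morawetz identities. Planchon and Vega \cite{PV} bounded $\|u\|_{L^6(\R^2)}$ for $H^1$ data. Ifrim and Tataru \cite{IT1} proved $\|u\|_{L^6(\R^2)}\le C\|u_0\|_{L^2}$, and rougher data are treated in \cite{IMT}. For \eqref{eq:nls} the sextic term in these identities has the wrong sign, and the bounds of \cite{IT2} grow with the length of the time interval, as solitons force them to. This leaves the question whether solitons are the only obstruction to a global space-time bound. Theorem \ref{th:main} shows that they are. Our exponent $s$ is effective but large. We do not obtain $s=6$, and we do not know whether that value is admissible.

The inverse scattering method gives the decay rate $|t|^{-1/2}$ for radiation, provided that the datum lies in a weighted space and has no spectral singularities, see \cite{DZ,DP,CP,BJM}. The constants depend on the weighted norm and on the size of the reflection coefficient. Spectral singularities occur even for Schwartz data \cite{Z}, and one special case is analyzed in \cite{Kam}.

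Outside that class the rate itself can fail. The rogue waves of infinite order \cite{BLM,BM} decay no faster than $|t|^{-1/3}$. By \cite{BLaM} they belong to every Sobolev space $H^k$ and have no eigenvalues, and their scattering function is a singular inner function generated by a Dirac mass. They are covered by Theorem \ref{th:main}, and such atoms are the main difficulty in the proof.

We solve no Riemann--Hilbert problem. To each point of space-time we attach a subharmonic function of $z$ which measures the mass located near that point. It is similar in spirit to the entropy of Bessonov and Denisov \cite{BD}. We then count the points where this function is large.

Mass with two different velocities is handled by a Phragm\'en--Lindel\"of argument and the Erd\H{o}s--Szekeres theorem \cite{ES}. For mass with a single velocity we use the Wronskian trick from the proof of the Mason--Stothers $abc$ theorem; see \cite{Dy} for versions of that theorem for analytic functions. For part (3) we reduce to a solution without eigenvalues by B\"acklund transformations. This reduction is taken from Deift and Park \cite{DP}, Mizumachi and Pelinovsky \cite{MP} and Cuccagna and Pelinovsky \cite{CP}; see also Koch and Tataru \cite{KT}.

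Section \ref{sec:scatt} sets up the direct scattering theory for $L^2$ potentials. Section \ref{sec:rad} contains the counting argument for solutions without eigenvalues. Section \ref{sec:proof} deduces Theorem \ref{th:main}.

\section{Direct scattering for square integrable potentials}\label{sec:scatt}

Write $z=\xi+\im y$ and $P(z)=\Im z/|z|^2$. For a function $F$ on $\C_+$ and a set $J\subset\R$, put
\[
F[J,y]=\int_JF(\xi+\im y)\,d\xi .
\]
The next lemma is essentially known, compare \cite{KT,BLaM}.

\begin{lemma}\label{lem:jost}
Let $\|U\|_{L^2}\le1$. For $z\in\C_+$, system \eqref{eq:zs} has unique solutions $e^{-\im xz}m^-$ and $e^{\im xz}m^+$ with $m^-\to(1,0)^T$ as $x\to-\infty$ and $m^+\to(0,1)^T$ as $x\to+\infty$. The vectors $m^\pm$ are analytic in $z$, continuous in $(U,x,z)$, and satisfy $|m^\pm|\le1$. The zeros $z_j$ of $a=\det[m^-,m^+]$ are the eigenvalues, and for a positive measure $\mu$,
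\begin{equation}\label{eq:fact}
-\log|a(z)|=\sum_j\log\Big|\frac{z-\overline z_j}{z-z_j}\Big|+\int_\R P(z-\xi')\,d\mu(\xi'),\qquad
2\sum_j\Im z_j+\mu(\R)\le\frac12 .
\end{equation}
\end{lemma}

\proof The equations for $m=m^-$ are
\[
m_1(x)=1+\int_{-\infty}^xUm_2\,dx',\qquad m_2(x)=-\int_{-\infty}^xe^{2\im z(x-x')}\overline Um_1\,dx' .
\]
Eliminating $m_2$ gives a Volterra equation for $m_1$. Its kernel is bounded by $|U(x')|\int_{x'}^\infty e^{-2y(x''-x')}|U(x'')|\,dx''$, whose integral in $x'$ is at most $1/(2y)$. So the Neumann series converges, with the stated regularity, and
\begin{equation}\label{eq:m1}
|m_1^--1|\le e^{1/(2y)}-1 .
\end{equation}
Since $\partial_x|m^-|^2=-4y|m_2^-|^2$, we have $|m^-|\le1$. The case of $m^+$ is symmetric.

The Wronskian $a$ vanishes exactly when the solution decaying at $-\infty$ also decays at $+\infty$. We have $|a|\le1$ and $a=\lim_{x\to+\infty}m_1^-$. Thus \eqref{eq:m1} gives $\limsup_{y\to\infty}(-y\log|a(\im y)|)\le1/2$. Now \eqref{eq:fact} follows from the canonical factorization of bounded analytic functions \cite[Ch.~II]{Ga} and Fatou's lemma. \qed

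\medskip
The multiplicity of an eigenvalue means its order as a zero of $a$.

From now on $u$ solves \eqref{eq:nls} with $\|u_0\|_{L^2}\le1$. For a point $p=(x_p,t_p)\in\R^2$, let $m_p^\pm(z)$ be the vectors $m^\pm$ of the potential $u(t_p)$ at $x=x_p$. For two points set
\[
\theta(z)=\theta_{pq}(z)=(x_q-x_p)z+2(t_q-t_p)z^2,\qquad\text{so that }\ \Im\theta(z)=y\,\theta'(\xi).
\]
For a column vector $m$, let $\check m$ be the row vector $(m_2,-m_1)$.

\begin{lemma}\label{lem:G}
The function $a$ of $u(t)$ does not depend on $t$. The matrix
\begin{equation}\label{eq:G}
G=e^{-\im\theta}K_1-e^{\im\theta}K_2,\qquad K_1=a^{-1}m_q^-\check m_p^+,\quad K_2=a^{-1}m_q^+\check m_p^-,
\end{equation}
extends to an entire function of $z$. It satisfies $\det G=1$ and $G(\overline z)^*=G(z)^{-1}$, and $\log\|G(z)\|=O(1+|z|)$ for $|y|\le1$. Moreover $m_q^\mp=e^{\pm\im\theta}Gm_p^\mp$.
\end{lemma}

\proof For Schwartz data it is classical \cite{FT} that $a$ is conserved, and that $e^{\pm\im(xz+2tz^2)}m^\pm$ also solve
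\begin{equation}\label{eq:laxt}
\psi_t=\big(-2\im z^2\sigma_3+2zQ+\im\sigma_3(Q_x-Q^2)\big)\psi .
\end{equation}
Then \eqref{eq:G} is the transfer matrix of \eqref{eq:zs} and \eqref{eq:laxt} from $p$ to $q$. The coefficients of these equations are trace free polynomials in $z$, skew-Hermitian for real $z$. So $G$ is entire and satisfies the stated identities. In particular $\|G(\overline z)\|=\|G(z)\|$.

By \eqref{eq:G}, $\log\|G\|\le|\Im\theta|-\log|a|+\log2$ in $\C_+$. By \eqref{eq:fact}, $(-\log|a|)[\R,y]\le\pi/2$ for all $y>0$. The sub-mean value inequality on unit discs therefore bounds $\log\|G(z)\|$ by $(1+|z|)(1+|y|)$ times a constant depending only on $p,q$.

For general $u_0$, approximate by Schwartz data of norm at most $1$, and use Theorem \ref{th:L2}, Lemma \ref{lem:jost} and Montel's theorem. \qed

\medskip
\emph{Until the end of Section \ref{sec:rad} we assume that $u_0$ has no eigenvalues.} Then $A=-\log|a|$ is harmonic in $\C_+$, and
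\begin{equation}\label{eq:A}
0\le A\le\frac1{2y},\qquad A[\R,y]\le\frac\pi2 .
\end{equation}
Put $\Phi_p^\pm=-\log|m_p^\pm|\ge0$. For a finite nonempty set $B\subset\R^2$ define
\[
D_B=A-\min_{p\in B}\Phi_p^+-\min_{p\in B}\Phi_p^-,\qquad D_p=D_{\{p\}}=\log\frac{|m_p^-||m_p^+|}{|a|}.
\]
These functions are continuous and subharmonic, and $0\le D_p\le D_B\le A$ for $p\in B$. In \eqref{eq:G} we have
\begin{equation}\label{eq:K}
\log\|K_1\|=A-\Phi_q^--\Phi_p^+,\qquad\log\|K_2\|=A-\Phi_q^+-\Phi_p^- .
\end{equation}
Each of these is at most $D_{\{p,q\}}$, and their sum is $D_p+D_q$.

Let $J^\sigma$ be the open $\sigma$-neighbourhood of $J$. A bounded subharmonic function in a half-plane lies below its Poisson integral. Estimating the tail of the Poisson kernel, we get for $0<y'<y$
\begin{equation}\label{eq:poisson}
A[J,y]\le\pi\mu(J^\sigma)+y/\sigma,\qquad D_p[J,y]\le D_p[J^\sigma,y']+y/\sigma .
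\end{equation}
In particular $D_p[\R,y]$ is nonincreasing in $y$.

\begin{lemma}\label{lem:mass}
If $\|u(t)\|_{ul}>\delta>0$, there is $p=(x,t)$ with $D_p[\R,y]\ge c\delta^4$ for all $0<y\le1$.
\end{lemma}

\proof We work on the line $\Im z=Y$, with $Y$ large. Let $f^-=m_2^-/m_1^-$ and $f^+=m_1^+/m_2^+$. By \eqref{eq:m1} and Cauchy--Schwarz, $|f^\pm|\le2Y^{-1/2}$. Lagrange's identity gives
\[
e^{2D_p}=1+\frac{|f^-+\overline{f^+}|^2}{|1-f^-f^+|^2},\qquad\text{hence}\quad D_p\ge c\,|f^-+\overline{f^+}|^2 .
\]
The Riccati equation for $f^-$ reads
\[
f^-=f_0^--\int_{-\infty}^xe^{2\im z(x-x')}u\,(f^-)^2dx',\qquad f_0^-=-\int_{-\infty}^xe^{2\im z(x-x')}\overline u\,dx' .
\]
Regard the quadratic term as a linear operator applied to one of the factors $f^-$. This operator has norm at most $1/Y$ on $L^\infty_xL^2_\xi$, and also on $L_x^\infty$ for each fixed $\xi$. Since $\|f_0^-\|_{L^2_\xi}\le\sqrt\pi$, we obtain $\|f^--f_0^-\|_{L^2_\xi}\le C/Y$. The same holds for $f^+$, with $f_0^+=-\int_x^\infty e^{2\im z(x'-x)}u\,dx'$. By Plancherel,
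\[
\|f_0^-+\overline{f_0^+}\|_{L^2_\xi}^2=\pi\int_\R e^{-4Y|x-x'|}|u(t,x')|^2dx' .
\]
Averaging in $x$ over a unit interval that carries mass at least $\delta^2$, we find $x$ for which this is at least $c\delta^2/Y$. The choice $Y=C\delta^{-2}$ gives $D_p[\R,Y]\ge c\delta^4$, and monotonicity in $y$ completes the proof. \qed

\section{Dispersion in the absence of eigenvalues}\label{sec:rad}

\begin{theorem}\label{th:count}
Suppose that $\|u_0\|_{L^2}\le1$ and that $u_0$ has no eigenvalues. For $0<\delta\le1$, the number of $n\in\Z$ with $\sup_{t\in I_n}\|u(t)\|_{ul}>\delta$ is at most $C\delta^{-C}$.
\end{theorem}

The proof takes up this section. Throughout, $\kappa>0$ is a parameter smaller than a suitable absolute constant.

\subsection{Points which are ordered along a range of frequencies}

Mass with spectral parameter $\xi$ is expected to move along the lines $x+4\xi t={\rm const}$. It should therefore not visit two points for which $|\theta'(\xi)|$ is large. The following lemma makes this precise.

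\begin{lemma}\label{lem:chain}
Let $I\ne\R$ be a closed interval and $0<y\le\sigma\le1$. Put $I'=\{\xi\in I:\dist(\xi,\partial I)\ge\sigma\}$. Let $B_1,\dots,B_n$ be finite nonempty sets such that
\[
\theta_{pq}'(\xi)\ge y^{-2}+\dist(\xi,\partial I)\qquad\text{for }\xi\in I,\ p\in B_j,\ q\in B_{j+1}.
\]
Then $\sum_jD_{B_j}[I',y]\le2+3ny/\sigma$.
\end{lemma}

\proof Fix $p\in B_j$ and $q\in B_{j+1}$. The subharmonic function $g=\log\|e^{\im\theta}G\|$ vanishes on $\R$. In the region $\{\Re z\in I,\ \Im z>0\}$, the inequality $\theta'\ge1$ on $I$ gives
\[
g\le A+\log(1+e^{-2\Im z})\le1/\Im z .
\]
Hence $g\le b:=\sum_{e\in\partial I}P(z-e)$ on the boundary of this region. By Lemma \ref{lem:G}, $g$ grows at most linearly in the region, which lies in a quadrant. The Phragm\'en--Lindel\"of principle gives $g\le b$ throughout.

Now use $K_1=e^{\im\theta}G+e^{2\im\theta}K_2$, together with \eqref{eq:A} and \eqref{eq:K}. At $z=\xi+\im y$ with $\xi\in I$ we find
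\[
A-\Phi_p^+\le\Phi_q^-+\omega,\qquad\omega:=b+\exp\big(-1/y-2y\dist(\xi,\partial I)\big).
\]
Thus $A-\min_{B_j}\Phi^+\le\min_{B_{j+1}}\Phi^-+\omega$. The sum of the $D_{B_j}$ telescopes, and is at most $A+n\omega$. Finally $\int_{I'}\omega\,d\xi\le2y/\sigma+y^{-1}e^{-1/y}\le3y/\sigma$. \qed

\medskip
To a frequency scale $0<r\le1$ we attach the height $\kappa^2r$ and the time
\[
T(r)=\kappa^{-4}r^{-3},\qquad\text{so that }\ rT(r)=(\kappa^2r)^{-2}.
\]

\begin{lemma}\label{lem:two}
Let $\xi_0\in\R$ and $0<r\le1$. Let $B_1,\dots,B_n$ be finite sets, separated from one another in time by at least $10T(r)$, on each of which $x+4\xi_0t$ varies by at most $9rT(r)$. Assume that, for every $j$,
\[
D_{B_j}[(-\infty,\xi_0-r),\kappa^2r]\ge\kappa/2,\qquad D_{B_j}[(\xi_0+r,\infty),\kappa^2r]\ge\kappa/2 .
\]
Then $n\le C\kappa^{-2}$.
\end{lemma}

\proof Order the sets by time and choose a point in each. By the Erd\H{o}s--Szekeres theorem, $x+4\xi_0t$ is monotone along $n'\ge\sqrt n$ of these points.

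Suppose it is nondecreasing, and let $I=[\xi_0+r/2,\infty)$. For $p,q$ in consecutive sets of the subsequence and $\xi\in I$,
\[
\theta'_{pq}(\xi)\ge-18rT(r)+40T(r)(\xi-\xi_0)\ge rT(r)+\dist(\xi,\partial I).
\]
Lemma \ref{lem:chain} with $\sigma=r/2$ gives $n'\kappa/2\le2+6n'\kappa^2$, so $n'\le8/\kappa$. In the nonincreasing case, reverse the order and take $I=(-\infty,\xi_0-r/2]$. \qed

\subsection{Points whose mass sits at one frequency}

Fix $v\in\R$. For $r>0$ consider the distance
\[
d_r(p,q)=|x_q-x_p+4v(t_q-t_p)|\,r^2+|t_q-t_p|\,r^3 .
\]
It comes from a norm on the plane. So for $\lambda\ge1$, a set of diameter $\lambda d$ splits into $C\lambda^2$ sets of diameter at most $d$.

\begin{proposition}\label{prop:atom}
Let $0<r_*\le r_1\le\kappa^2$, $0<y_*\le\kappa r_*$ and $r_1/\kappa\le R\le\infty$. Let $B$ be a finite set such that
\begin{itemize}
\item[(i)] $D_B[\{r_*<|\xi-v|<2R\},y_*]\le6\kappa$;
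\item[(ii)] $D_p[\{|\xi-v|<R\},3r_1]\ge\sqrt\kappa/2$ for all $p\in B$;
\item[(iii)] $d_{r_*}(p,q)\le\kappa^{-5}$ and $d_{r_1}(p,q)\ge\kappa^3$ for distinct $p,q\in B$.
\end{itemize}
Then $\sharp B\le\kappa^{-C}$.
\end{proposition}

The hypotheses pass to subsets. After replacing $B$ by a subset with at least $\kappa^C\sharp B$ elements, we may assume
\begin{equation}\label{eq:sep}
d_{r_*}(p,q)\le1,\qquad d_{r_1}(p,q)\ge\kappa^{-15}\qquad\text{for distinct }p,q\in B .
\end{equation}
Translating $z$ by $v$, we may also take $v=0$. This replaces $x$ by $x+4vt$ and adds to $\theta$ a real constant, which plays no role.

\subsubsection{Means over semicircles}

Put $w=z-\im y_*$, and view all functions as functions of $w\in\C_+$. Let $N$ be the Poisson integral, in $\Im w>0$, of the boundary values of $D_B$ restricted to $|\xi|>r_*$. Use (i) for $|\xi|<2R$ and \eqref{eq:A} for $|\xi|\ge2R$. This gives
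\begin{equation}\label{eq:N}
N(w)\le C\kappa/\Im w\quad\text{for }|w|\le2r_1,
\end{equation}
and shows that the integral of $N$ over the segment $\{|\xi|<R,\ \Im z=3r_1\}$ is at most $C\kappa$.

For $S\subset B$ the function $(D_S-N)_+$ is bounded and subharmonic, and it vanishes at real $w$ with $|w|>r_*$. For $r\ge r_*$ we introduce its Carleman mean
\[
c_S(r)=\frac{2r}\pi\int_0^\pi(D_S-N)_+(re^{\im\phi})\sin\phi\,d\phi,\qquad c_p=c_{\{p\}} .
\]
By \eqref{eq:A}, $c_S\le1$. In $|w|>r$, the function $(D_S-N)_+$ lies below the harmonic extension $\sum_kb_k(r/|w|)^k\sin(k\arg w)$ of its boundary values. Here $b_1=c_S(r)/r$ and $|b_k|\le kb_1$. Consequently $c_S$ is nonincreasing, and
\begin{equation}\label{eq:maj}
D_S(w)\le(1+Cr/|w|)\,c_S(r)P(w)+N(w)\qquad\text{for }|w|\ge2r .
\end{equation}
Take $S=\{p\}$ and $r=r_1$, and integrate over the segment in (ii). We obtain
\begin{equation}\label{eq:low}
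c_p(r)\ge X_*:=c\sqrt\kappa\qquad\text{for }p\in B,\ r_*\le r\le r_1 .
\end{equation}

In the next two lemmas we fix $S\subset B$, $\rho\ge r_*$ and $X$ with
\[
c_S(\rho)\le X,\qquad\kappa\le X\le1 .
\]
The first says that nearby points have nearly the same mean.

\begin{lemma}\label{lem:merge}
Let $3\rho\le r\le r_1$ and $p\in S'\subset S$. Suppose that $d_r(p,q)\le X$ for all $q\in S'$. Then for each pair $(p,q)$ with $q\in S'$,
\begin{equation}\label{eq:merge1}
\log\|G(z)\|+|\Im\theta(z)|\le CX|z|/r^2\qquad\text{for }|z|\le r/2 .
\end{equation}
Moreover,
\begin{equation}\label{eq:merge2}
c_{S'}(\sigma)\le c_p(\sigma)+CX(\sigma/r)^2\qquad\text{for }r_*\le\sigma\le r/4 .
\end{equation}
\end{lemma}

\proof The bound on $\Im\theta$ follows from the definition of $d_r$, and holds for $|z|\le r$. Let $g=\log\|G\|\ge0$. On the upper half of the circle $|z|=r$ we have $g\le CX/r+D_S$.

Where $\Im z\ge2y_*$, inequalities \eqref{eq:N} and \eqref{eq:maj} give $D_S\le CX/\Im z$. The two remaining arcs have angle at most $C\kappa$, and there $D_S\le1/(2\Im z)$. Hence
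\[
\int_0^\pi g(z=re^{\im\phi})\sin\phi\,d\phi\le CX/r .
\]
Since $g$ is subharmonic and vanishes on $\R$, the sine expansion in the half-disc gives \eqref{eq:merge1} for $\Im z\ge0$. The case $\Im z<0$ follows by symmetry.

By Lemma \ref{lem:G}, $|\Phi_q^\pm-\Phi_p^\pm|\le g+|\Im\theta|$. So $D_{S'}\le D_p+CX\sigma/r^2$ on $|w|=\sigma$, which yields \eqref{eq:merge2}. \qed

\subsubsection{The Wronskian argument}

The second lemma says that two distant points cannot use the same mass, even when $\theta'$ vanishes at the frequency of that mass.

\begin{lemma}\label{lem:wr}
Let $p,q\in S$ and $d_r(p,q)=X$. Suppose that $\kappa/X\le\epsilon\le1/100$, $\rho\le\epsilon^3r$ and $\epsilon^{-3}r\le r_1$. Then, for an absolute constant $C_0$,
\[
c_p(\epsilon^{-3}r)+c_q(\epsilon^{-3}r)\le c_p(\epsilon^3r)+C_0\epsilon X .
\]
\end{lemma}

\proof Put $\tau=\epsilon^2r$. By \eqref{eq:merge2} with $\sigma=\epsilon^3r$, and by \eqref{eq:maj},
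\begin{equation}\label{eq:h}
D_{\{p,q\}}\le h:=bP+N\quad\text{for }|w|\ge\tau/2,\qquad b:=c_p(\epsilon^3r)+C\epsilon X\le CX .
\end{equation}
Fix $w_0$ with $|w_0|=\epsilon^{-3}r$ and $y_0:=\Im w_0\ge\epsilon|w_0|$. We claim that
\begin{equation}\label{eq:claim}
D_p(w_0)+D_q(w_0)\le bP(w_0)+C\epsilon X/y_0 .
\end{equation}
The lemma follows by integrating \eqref{eq:claim} over the semicircle. Indeed, by \eqref{eq:h}, the two omitted arcs contribute $O(\epsilon X)$ to the means.

Since $y_0\le r_1\le\kappa^2$ and $\epsilon\ge\epsilon X\ge\kappa$, we have
\begin{equation}\label{eq:big}
\epsilon X/y_0\ge1/\kappa\ge1/\epsilon .
\end{equation}
The matrices $K_1,K_2$ have rank one. We can therefore choose a constant unit row vector $\ell$ and a constant unit column vector $\ell'$ such that the analytic functions $F_j=\ell K_j\ell'$ satisfy $|F_j(w_0)|\ge\frac12\|K_j(w_0)\|$ for $j=1,2$. By \eqref{eq:K},
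\begin{equation}\label{eq:F}
|F_j|\le e^h\ \text{ for }\Im w\ge\tau/2,\qquad\log|F_1F_2|(w_0)\ge D_p(w_0)+D_q(w_0)-\log4 .
\end{equation}
Let $\gamma=\ell G\ell'=e^{-\im\theta}F_1-e^{\im\theta}F_2$. The Wronskian of $e^{-\im\theta}F_1$ and $e^{\im\theta}F_2$ can be written in two ways:
\begin{equation}\label{eq:W}
W=2\im\theta'F_1F_2+F_1F_2'-F_1'F_2=\gamma\,(e^{\im\theta}F_2)'-\gamma'e^{\im\theta}F_2 .
\end{equation}
The first expression contains no exponential. The second is small wherever $G$ is not large.

\emph{Upper bound for $W$.} The function $F_j$ is the product of an analytic function bounded by $1$ and the exponential of an analytic function with real part $h$. As $h$ is positive and harmonic, $|\nabla h|\le h/\Im w$. Hence $|F_j'|\le C(1+h)e^h/\tau$ for $\Im w\ge\tau$.

In this half-plane, both $|\theta'|$ and $(1+h)/\tau$ are bounded by
\[
\Lambda:=C\,\frac X{\tau^2}\,\frac{|w+\im r|}r\,e^N .
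\]
After enlarging $C$, the first expression in \eqref{eq:W} gives $|W|\le\Lambda e^{2h}$ for $\Im w\ge\tau$. On the segment $\{\Im w=\tau,\ |\xi|\le\epsilon r\}$ we use the second expression, with \eqref{eq:merge1} and Cauchy's estimate for $\gamma'$ on discs of radius $\tau$. This gives $|W|\le\Lambda\exp(h+C\epsilon X/r)$ on the segment.

Thus the subharmonic function $\log|W|-\log\Lambda-h-N$ is bounded above in $\Im w\ge\tau$. On the line $\Im w=\tau$ it is at most
\[
(C\epsilon X/r)\,\mathbf 1_{|\xi|\le\epsilon r}+bP\,\mathbf 1_{|\xi|>\epsilon r},
\]
and this function has integral at most $C\epsilon X$. By the Poisson inequality,
\begin{equation}\label{eq:Wup}
\log|W|\le\log\Lambda+h+N+\frac{C\epsilon X}{\Im w-\tau}.
\end{equation}

Let $\Delta$ be the disc with centre $w_0$ and radius $\epsilon y_0$. For real $x,t$ one has $|x+4tz|\ge\max(|x|,4|t||z|)\Im z/|z|$. Therefore
\begin{equation}\label{eq:thlow}
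|\theta'|\ge c\epsilon X/r^2\quad\text{on }\Delta ,
\end{equation}
and so $\Lambda e^{-N}/|\theta'|\le C\epsilon^{-8}$ on $\Delta$. There we also have $|P-P(w_0)|\le C\epsilon/y_0$. Combining \eqref{eq:Wup} with \eqref{eq:N} and \eqref{eq:big}, we get
\begin{equation}\label{eq:Wdisc}
\log|W/\theta'|\le bP(w_0)+C\epsilon X/y_0\quad\text{on }\Delta .
\end{equation}

\emph{Lower bound for $W$.} We use Landau's lemma \cite[\S3.9]{Ti}. Suppose that $F$ is analytic and $|F/F(w_0)|\le e^M$ for $|w-w_0|\le\varrho$, with $M>1$. Then
\[
F'/F=\sum_i(w-w_i)^{-1}+O(M/\varrho)\qquad\text{for }|w-w_0|\le\varrho/4 .
\]
The sum runs over the zeros in $|w-w_0|\le\varrho/2$, of which there are $O(M)$ by Jensen's formula.

By \eqref{eq:F} and $D_p,D_q\ge0$, this applies to $F_1$ and $F_2$ with $\varrho=y_0/2$ and $M=CX/y_0$. So the mean of $|F_1'/F_1|+|F_2'/F_2|$ over $\Delta$ is at most
\[
CX/(\epsilon y_0^2)\le C\epsilon^3X/r^2 .
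\]
By \eqref{eq:thlow} and Chebyshev's inequality, $|F_1'/F_1|+|F_2'/F_2|\le|\theta'|$ outside a subset of $\Delta$ of relative area $C\epsilon^2$.

Off this subset, \eqref{eq:W} gives $|F_1F_2|\le|W/\theta'|$. On it we still have $\log|F_1F_2|\le CX/y_0$. The sub-mean value inequality and \eqref{eq:Wdisc} now give
\[
\log|F_1F_2|(w_0)\le bP(w_0)+C\epsilon X/y_0 .
\]
Together with \eqref{eq:big} and \eqref{eq:F}, this proves \eqref{eq:claim}. \qed

\subsubsection{Proof of Proposition \ref{prop:atom}}

For $0<X\le1$, let $n(X)$ be the largest cardinality of a set $S\subset B$ such that, for some $\rho\in[r_*,r_1]$, both $c_S(\rho)$ and the $d_\rho$-diameter of $S$ are at most $X$. By \eqref{eq:sep}, $\sharp B=n(1)$. By \eqref{eq:low}, $n(X)=0$ for $X<X_*$. We will show that
\begin{equation}\label{eq:rec}
n(X)\le C+C\sum_{j\ge0}2^{Cj}\,n\big(\tfrac23\,2^{-j}X\big)\qquad\text{for }X_*\le X\le1 .
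\end{equation}
Choose $\beta$ so large that $C(2/3)^\beta\sum_j2^{(C-\beta)j}\le1/2$. Then \eqref{eq:rec} gives $n(X)\le2C(X/X_*)^\beta$ by induction, and the proposition follows.

Fix an absolute constant $\epsilon_0\le1/100$ with $C_0\epsilon_0\le1/10$. Set $\epsilon_j=2^{-j}\epsilon_0$ and $X_j=2^{-j}X$. With $\epsilon=\epsilon_j$, the error in Lemma \ref{lem:wr} is at most $X_j/10$. Call $j$ \emph{admissible} if $X_j\ge X_*/2$. For such $j$ we have $\epsilon_j\ge\epsilon_jX\ge\kappa$.

Take $S$ and $\rho$ as in the definition of $n(X)$. After splitting $S$ into boundedly many parts, we may assume that its $d_\rho$-diameter is at most $\epsilon_0^9X$. The sets $\{r\in[\rho,r_1]:c_p(r)\ge\frac35X\}$, for $p\in S$, are nested. Fix $p$ for which this set is largest.

For $q\in S\setminus\{p\}$ define $r(q)$ by $d_{r(q)}(p,q)=X$. The bound on the diameter and \eqref{eq:sep} give
\[
\epsilon_0^{-3}\rho\le r(q)\le\kappa^5r_1 .
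\]
In particular, all radii used below are at most $r_1$. Consider the inequality
\begin{equation}\label{eq:light}
c_q\big(\epsilon_j^{-3}r(q)\big)<\tfrac35X_j .
\end{equation}
It holds for $j=0$. Otherwise the choice of $p$ would give $c_p(\epsilon_0^{-3}r(q))\ge\frac35X$ as well, and Lemma \ref{lem:wr} would give $\frac65X\le\frac{11}{10}X$.

If \eqref{eq:light} holds for an admissible $j$, then $j+1$ is admissible by \eqref{eq:low}. So there is $j=j(q)$, with $j+1$ admissible, such that \eqref{eq:light} holds for $j$ and fails for $j+1$. Sort the points $q$ into classes according to $j(q)$ and the dyadic interval $(r'/2,r']$ containing $r(q)$.

\emph{There are at most $C(j+1)2^j$ classes with a given $j$.} Only $O(j+1)$ of them contain a point with $\epsilon_{j+1}^3r(q)<\rho$. For $q$ in any other class, Lemma \ref{lem:wr} gives
\[
c_p\big(\epsilon_{j+1}^3r(q)\big)-c_p\big(\epsilon_{j+1}^{-3}r(q)\big)\ge\tfrac12X_{j+1}.
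\]
Choose one $q$ in each of these classes. The intervals $[\epsilon_{j+1}^3r(q),\epsilon_{j+1}^{-3}r(q)]$ overlap at most $C(j+1)$ times. On $[\rho,r_1]$ the function $c_p$ is monotone with values in $[0,X]$. The bound on the number of classes follows.

\emph{Each class has at most $C2^{Cj}n(\frac23X_j)$ elements.} Let $\sigma=\epsilon_j^{-3}r'$. By \eqref{eq:light}, $c_q(\sigma)<\frac35X_j$ on the class. The $d_{r'}$-diameter of the class is at most $16X$. So it splits into $C2^{Cj}$ parts $S'$ whose $d_{\sigma/\epsilon_j}$-diameter is at most $X_j/2$. By \eqref{eq:merge2}, with $r=\sigma/\epsilon_j$ and any base point in $S'$,
\[
c_{S'}(\sigma)\le\tfrac35X_j+C\epsilon_j^2X\le\tfrac23X_j ,
\]
provided $\epsilon_0$ was chosen small enough. Hence $\sharp S'\le n(\frac23X_j)$.

These two counts prove \eqref{eq:rec}. \qed

\subsection{Proof of Theorem \ref{th:count}}

Put $\sqrt\kappa=c\delta^4$, with $c$ small, and $\rho_0=\kappa^3$. Let $E\subset\R^2$ be any finite set whose points are separated in time by at least $10T(\rho_0)=10\kappa^{-13}$, and such that
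\begin{equation}\label{eq:event}
D_p[\R,y]\ge\sqrt\kappa\qquad\text{for }p\in E,\ 0<y\le1 .
\end{equation}
By Lemma \ref{lem:mass}, it suffices to prove $\sharp E\le\kappa^{-C}$.

Let $v\in\R$, $0<r\le\rho_0$ and $T=T(r)$. A \emph{$(v,r)$-box} is a nonempty set
\[
B=\{(x,t)\in E:\ jT\le t<(j+1)T,\quad krT\le x+4vt<(k+1)rT\},\qquad j,k\in\Z .
\]
Call $B$ \emph{tight} if $D_B[\{|\xi-v|>3r\},\kappa^2r]\le\kappa$, and \emph{loose} otherwise. Say that a point $p$ \emph{charges} $(v,r)$ if $D_p[\{|\xi-v|\le r\},\kappa^2r]\ge\kappa$.

\begin{lemma}\label{lem:box}
A tight $(v,r)$-box has at most $\kappa^{-C}$ points. At most $C\kappa^{-3}$ loose $(v,r)$-boxes contain a point which charges $(v,r)$.
\end{lemma}

\proof The first claim is Proposition \ref{prop:atom} with $r_*=3r$, $y_*=\kappa^2r$, $r_1=\kappa^2$ and $R=\infty$. Indeed, (i) is tightness and (ii) is \eqref{eq:event}. For (iii), we have $d_{3r}\le36\kappa^{-4}$ on the box, while $d_{r_1}\ge10\kappa^{-7}$ for distinct points of $E$.

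For the second claim, first fix the time index $j$. Consider boxes containing a charging point whose indices $k$ are congruent modulo $11$, and order them by $k$. For $p,q$ in consecutive boxes, $\theta'_{pq}\ge10rT-8rT=2rT$ on $I=[v-2r,v+2r]$. Lemma \ref{lem:chain} with $\sigma=r$ shows that there are at most $C/\kappa$ such boxes.

Next take loose boxes containing a charging point, whose time indices are distinct and congruent modulo $11$. Those with $D_B[(v+3r,\infty),\kappa^2r]\ge\kappa/2$ satisfy the hypotheses of Lemma \ref{lem:two} with $\xi_0=v+2r$. The others satisfy them with $\xi_0=v-2r$. So only $C\kappa^{-2}$ time indices occur. \qed

\medskip
It remains to show that polynomially many pairs $(v,r)$ account for all of $E$.

\emph{Choice of frequencies and scales.} Choose a nonempty set $V\subset\R$ with at most $1/\kappa$ points, such that each component of $\R\setminus V$ has $\mu$-measure at most $\kappa$. For $v\in V$, the nondecreasing function
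\[
k_v(\sigma)=\lfloor\kappa^{-1}\mu([v-\sigma,v+\sigma])\rfloor
\]
has at most $1/\kappa$ jumps.

Among the radii $r=2^{-n}\rho_0$, $n\ge0$, keep $\rho_0$ and those for which some $k_v$ is not constant on $[\kappa^4r,r/\kappa]$. Add one more radius of this form, smaller than all of these, and so small that there are at most four $(v,r)$-boxes for each $v\in V$. We obtain $\rho_0>\rho_1>\dots>\rho_K$ with $K\le\kappa^{-3}$.

If $\rho_{i+1}<\rho_i/2$, then every $k_v$ is constant on $[2\kappa^4\rho_{i+1},\rho_i/(2\kappa)]$. In that case
\begin{equation}\label{eq:gap}
\mu\big(\{\kappa^3\rho_{i+1}/2<|\xi-v|<7\rho_i\}\big)\le\kappa\qquad\text{for all }v\in V .
\end{equation}

\emph{Points which charge no pair $(v,\rho_0)$ with $v\in V$.} Let $p$ be such a point, and consider the measure $D_p(\xi+\im\kappa^2\rho_0)\,d\xi$. It gives mass less than $\kappa$ to each interval $[v-\rho_0,v+\rho_0]$. By \eqref{eq:poisson}, it gives mass at most $4\kappa$ to each component of the complement of these intervals. Its total mass is at least $\sqrt\kappa$.

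Take the least $v\in V$ for which the mass to the left of $v-\rho_0$ is at least $\kappa$. That mass is at most $6\kappa$, so the mass to the right of $v+\rho_0$ is also at least $\kappa$. Lemma \ref{lem:two}, applied to singletons with $\xi_0=v$, shows that there are at most $C\kappa^{-3}$ such points in all.

\emph{Passing to the next scale.} Let $i<K$ and $v\in V$, and suppose that $p$ lies in a tight $(v,\rho_i)$-box. By \eqref{eq:event},
\begin{equation}\label{eq:core}
D_p[\{|\xi-v|\le3\rho_i\},\kappa^2\rho_i]\ge\sqrt\kappa-\kappa .
\end{equation}
Then \eqref{eq:poisson} gives $D_p[\{|\xi-v|\le4\rho_i\},\kappa^2\rho_{i+1}]\ge\sqrt\kappa-2\kappa$. We claim that $p$ charges $(v',\rho_{i+1})$ for some $v'\in V$, where either
\begin{itemize}
\item[(a)] $\rho_{i+1}<\rho_i/2$ and $v'=v$, or
\item[(b)] $\rho_{i+1}=\rho_i/2$ and $|v'-v|\le5\rho_i$.
\end{itemize}

If $\rho_{i+1}<\rho_i/2$, the set $\{\rho_{i+1}<|\xi-v|\le4\rho_i\}$ contributes at most $4\kappa$, by \eqref{eq:poisson} and \eqref{eq:gap}. So $p$ charges $(v,\rho_{i+1})$.

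If $\rho_{i+1}=\rho_i/2$, divide $\{|\xi-v|\le4\rho_i\}$ into $32$ intervals of length $\sigma=\rho_{i+1}/2$. One of them, $J$, has $D_p[J,\kappa^2\rho_{i+1}]>4\kappa$. By \eqref{eq:poisson}, $\mu(J^\sigma)>\kappa$. So $J^\sigma$ contains some $v'\in V$, and $p$ charges $(v',\rho_{i+1})$. This proves the claim.

\emph{Conclusion.} Take a point which charges some $(v,\rho_0)$. Apply the claim repeatedly, stopping when the current box is loose or when the scale $\rho_K$ is reached. By Lemma \ref{lem:box} and the choice of $\rho_K$, only $\kappa^{-C}$ boxes can occur at the stopping step.

A box at scale $\rho_0$ consists of one point. It therefore suffices to fix $i,v,v'$ as in (a) or (b), and a $(v',\rho_{i+1})$-box $B'$, and to bound the number of points of $B'$ which lie in tight $(v,\rho_i)$-boxes. By Lemma \ref{lem:box}, we need only count the tight $(v,\rho_i)$-boxes that meet $B'$.

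In case (b), $t$ varies on $B'$ by at most $8T(\rho_i)$, and $x+4vt$ by at most $C\rho_iT(\rho_i)$. So there are at most $C$ such boxes.

In case (a), fix the parities of $j$ and $k$, and choose one point of $B'$ in each such box. Apply Proposition \ref{prop:atom} to the chosen points, with
\[
r_*=\kappa^3\rho_{i+1},\qquad y_*=\kappa r_*,\qquad r_1=\kappa^2\rho_i/3,\qquad R=3\rho_i .
\]
Hypothesis (i) follows from $D_B\le A$, \eqref{eq:gap}, and \eqref{eq:poisson} with $\sigma=r_*/2$. Hypothesis (ii) follows from \eqref{eq:core}. For (iii), we have $d_{r_*}\le2\kappa^{-4}$ on $B'$, and $d_{r_1}\ge T(\rho_i)r_1^3=\kappa^2/27$ for distinct chosen points. So there are at most $\kappa^{-C}$ such boxes.

Hence $\sharp E\le\kappa^{-C}$, and Theorem \ref{th:count} is proved. \qed

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

Suppose first that $\|u_0\|_{L^2}\le1$ and that $u_0$ has no eigenvalues. Put $\delta_n=\sup_{t\in I_n}\|u(t)\|_{ul}\le1$. By Theorem \ref{th:count}, there is an absolute $s_0\ge1$ with
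\begin{equation}\label{eq:sum}
\sum_n\delta_n^{s_0}\le C .
\end{equation}
We take $s=4s_0$.

Ozawa and Tsutsumi \cite{OT} proved that
\[
\big\||\partial_x|^{1/2}\big(e^{\im t\partial_x^2}f\ \overline{e^{\im t\partial_x^2}g}\big)\big\|_{L^2(\R^2)}\le C\|f\|_{L^2}\|g\|_{L^2}.
\]
By Theorem \ref{th:L2}, $|u|^2u$ is bounded in $L^1(I_n,L^2)$ uniformly in $n$. Duhamel's formula and Minkowski's inequality then give $\||\partial_x|^{1/2}|u|^2\|_{L^2(I_n\times\R)}\le C$.

For $0<\epsilon\le1$ and $t\in I_n$, the convolution of $|u(t)|^2$ with $\epsilon^{-1}\mathbf 1_{[0,\epsilon]}$ has $L^1$ norm at most $1$ and $L^\infty$ norm at most $\delta_n^2/\epsilon$. It differs from $|u|^2$ by at most $C\epsilon^{1/2}$ in $L^2(I_n\times\R)$. Hence
\[
\|u\|_{L^4(I_n\times\R)}^4\le2\delta_n^2/\epsilon+C\epsilon .
\]
Taking $\epsilon=\delta_n$ and using \eqref{eq:sum}, we obtain part (1).

If in addition $u_0\in H^1$, conservation of mass and energy bounds $\|u(t)\|_{H^1}$ in terms of $\|u_0\|_{H^1}$. The Gagliardo--Nirenberg inequality on unit intervals gives $\|u(t)\|_{L^\infty}^2\le C\delta_n\|u(t)\|_{H^1}$ for $t\in I_n$. We have $\int|u|^sdx\le\|u\|_{L^\infty}^{s-2}$ and $(s-2)/2\ge s_0$. So \eqref{eq:sum} gives the bound in part (2), and scaling removes the restriction on the mass. The converse in part (2) is Lemma \ref{lem:nec} below.

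\medskip
For part (3) we recall some standard properties of \eqref{eq:back}, see \cite{DP,CP,KT}. Let $\eta=\Im\zeta$, and let $\Pi$ be the orthogonal projection onto $\psi$, so that $\widetilde U=U+4\eta\Pi_{12}$. The matrix
\[
\mathcal T(z)=z-\overline\zeta-2\im\eta\,\Pi
\]
maps solutions of \eqref{eq:zs} with potential $U$ to solutions with potential $\widetilde U$. If $U$ is a smooth solution of the NLS equation and $\psi$ also solves \eqref{eq:laxt}, then $\widetilde U$ solves the NLS equation. A direct computation from \eqref{eq:zs} gives
\begin{gather}
\Pi_x=[Q(U)-\im\Re\zeta\,\sigma_3,\Pi]+\eta(\sigma_3\Pi+\Pi\sigma_3-2\Pi\sigma_3\Pi),\label{eq:Pi}\\
|\widetilde U|^2=|U|^2+4\eta\,\partial_x\Pi_{11}.\label{eq:massB}
\end{gather}

\begin{lemma}\label{lem:remove}
Let $\|u_0\|_{L^2}\le1$ and $\eta_j=\Im z_j$. There are solutions $u^{(0)}=u,u^{(1)},\dots$ of the NLS equation, of $L^2$ norm at most $1$, such that $u^{(j)}(t)$ is a B\"acklund transform of $u^{(j-1)}(t)$ at $z_j$. The sequence ends at, or converges to, a solution $\widetilde u$ without eigenvalues, and
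\[
\|\widetilde u(t)\|_{L^2}\le1,\qquad|u^{(k)}-\widetilde u|\le2\sum_{j>k}\eta_j .
\]
\end{lemma}

\proof Apply \eqref{eq:back} to $u$ with $\zeta=z_1$ and $\psi=e^{-\im(x\zeta+2t\zeta^2)}m^-(\zeta)$. Then $|u^{(1)}-u|\le2\eta_1$. Since $\Pi_{11}\le1$ and $\Pi_{11}\to1$ as $x\to-\infty$, identity \eqref{eq:massB} gives $\|u^{(1)}(t)\|_{L^2}\le1$.

Perform the same transform, at the same $\zeta$, on Schwartz solutions approximating $u$. By Lemma \ref{lem:jost} the projections converge pointwise. So $u^{(1)}$ is a distributional solution in $L^\infty_tL^2_x\cap L^4_{loc}L^\infty_x$, continuous in time with values in $L^2_{loc}$. It therefore satisfies Duhamel's formula, and is a solution in the sense of Theorem \ref{th:L2}.

As $a(\zeta)=0$, the vector $\psi$ is also parallel to $m^+(\zeta)$. Thus $\mathcal T(z)$ tends to ${\rm diag}(z-\zeta,z-\overline\zeta)$ as $x\to-\infty$, and to ${\rm diag}(z-\overline\zeta,z-\zeta)$ as $x\to+\infty$. The new vector $m^-$ is $\mathcal Tm^-/(z-\zeta)$, and the new function $a$ is $a(z)(z-\overline\zeta)/(z-\zeta)$. So exactly one zero has been removed, and we can iterate.

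If there are infinitely many eigenvalues, \eqref{eq:fact} shows that $u^{(j)}$ converges uniformly. The limit $\widetilde u$ is a solution, by the same argument as for $u^{(1)}$. The spectrum of $\im\sigma_3(\partial_x-Q(U))$ in $\C_+$ consists of the eigenvalues of $U$, which are isolated. An isolated eigenvalue persists under bounded perturbations of small norm \cite[Ch.~IV, \S3]{Ka}. Since $\sup_{j>k}\eta_j\to0$ as $k\to\infty$, it follows that $\widetilde u(0)$ has no eigenvalues. \qed

\medskip
Now fix $t$, $x_0$ and $k$. Let $\Pi_j$ be the projection used to pass from $u^{(j-1)}(t)$ to $u^{(j)}(t)$. At this step $\mathcal T(z_j)=2\im\eta_j(1-\Pi_j)$. So $\Pi_j^\perp=1-\Pi_j$ projects onto a solution of \eqref{eq:zs} at $z_j$ with potential $u^{(j)}(t)$, and
\[
u^{(j-1)}=u^{(j)}+4\eta_j(\Pi_j^\perp)_{12}.
\]
Put $\varphi^{(k)}=0$. Let $\varphi^{(j-1)}$ be the B\"acklund transform of $\varphi^{(j)}$ at $z_j$ whose projection $\widehat\Pi_j$ equals $\Pi_j^\perp$ at $x=x_0$. Then $\varphi^{(0)}\in\mathcal S(u_0)$.

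Set $e(x)=\sum_{j\le k}\eta_j|\Pi_j^\perp-\widehat\Pi_j|$, with the Hilbert--Schmidt norm. We have
\[
|u^{(j)}-\varphi^{(j)}|\le|u^{(k)}|+4e\qquad\text{for }0\le j\le k .
\]
The commutator with a skew-Hermitian matrix does not contribute to the growth of this norm. So \eqref{eq:Pi} gives
\[
\partial_x|\Pi_j^\perp-\widehat\Pi_j|\le C|u^{(j)}-\varphi^{(j)}|+C\eta_j|\Pi_j^\perp-\widehat\Pi_j| .
\]
Since $\sum\eta_j\le1/4$, we get $e'\le C(|u^{(k)}|+e)$, with $e(x_0)=0$. By Gronwall's inequality,
\[
\|u(t)-\varphi^{(0)}\|_{L^2(x_0,x_0+1)}\le C\|u^{(k)}(t)\|_{ul}\le C\|\widetilde u(t)\|_{ul}+C\sum_{j>k}\eta_j .
\]
Let $k$ exhaust the eigenvalues. Then \eqref{eq:main3} follows from part (1) applied to $\widetilde u$. \qed

\medskip
We close with the fact that the absence of eigenvalues is necessary in parts (1) and (2).

\begin{lemma}\label{lem:nec}
If $u_0\in L^2(\R)$ has an eigenvalue $\zeta$, then $\|u(t)\|_{L^\alpha}\ge c(\Im\zeta)^{1-1/\alpha}$ for all $t\in\R$ and $2\le\alpha\le\infty$.
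\end{lemma}

\proof The point $\zeta$ is an eigenvalue of $u(t)$ for every $t$. Its eigenfunction is bounded and satisfies
\[
\psi_1(x)=-\int_x^\infty e^{\im\zeta(x'-x)}u\psi_2\,dx',\qquad\psi_2(x)=-\int_{-\infty}^xe^{\im\zeta(x-x')}\overline u\psi_1\,dx' .
\]
H\"older's inequality gives $\|\psi\|_{L^\infty}\le C(\Im\zeta)^{-1+1/\alpha}\|u(t)\|_{L^\alpha}\|\psi\|_{L^\infty}$. \qed

\end{document}
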